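\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\GH}{\mathrm{GH}}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\supp}{supp}

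\title[Souls and stability of tori]{A soul theorem and stability of tori under Ricci bounds in unbounded dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study compact Gromov-Hausdorff limits of Riemannian manifolds with a common lower Ricci bound $K$ and no bound on the dimension. The volume measures may concentrate, and geodesics in the limit may branch. We prove that every such limit deformation retracts, through $1$-Lipschitz maps, onto the support of the limit measure, which is an $\RCD(K,\infty)$ space. In particular, concentration is impossible if the limit is a closed topological manifold. This determines which closed Riemannian manifolds are limits. Combined with a splitting theorem for $\RCD(0,\infty)$ spaces, it shows that a closed aspherical manifold which is a limit of manifolds of almost nonnegative Ricci curvature, of arbitrary dimensions, is flat. For tori, the approximation is realized by harmonic maps, with rates independent of the dimension.
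\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Related known results}

By the work of Colding and Cheeger-Colding \cite{Col,ChC}, a closed $n$-manifold with almost nonnegative Ricci curvature, bounded diameter and first Betti number $n$ is Gromov-Hausdorff close to a flat torus. Gigli and Rigoni \cite{GR} proved the corresponding rigidity for $\RCD(0,N)$ spaces. Honda, Ketterer, Mondello, Perales and Rigoni \cite{HKMPR} described closeness to a flat torus in terms of harmonic maps with small Hessian, and deduced the stability of $3$-tori with a lower Ricci bound and almost nonnegative scalar curvature. Bryden and Xie \cite{BX} have since treated higher dimensions.

All these results require a bound on the dimension. So does the general theory of Ricci limit spaces, which starts from the Bishop-Gromov inequality. That inequality gives every ball of a fixed radius a definite fraction of the volume. As a consequence, the limit measure has full support, and analysis with respect to it describes the whole limit space.

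Much of the analysis survives in infinite dimension. The conditions $\CD(K,\infty)$ and $\RCD(K,\infty)$ are stable under convergence of measures \cite{LV,St06,AGS14,GMS}, and the former is also stable under concentration \cite{FS}. Earlier, Lott \cite{Lott} had shown that a smooth limit carrying a smooth positive limit density has Bakry-\'Emery tensor bounded below. These theorems concern only the \emph{support} of the limit measure, which can be a single point even when the Gromov-Hausdorff limit has large diameter. The splitting theorem is lost as well: hyperbolic space with a sufficiently convex weight is an $\RCD(0,\infty)$ space. It holds for smooth bounded weights \cite{Lic,FLZ} and for $\RCD(0,N)$ spaces with $N<\infty$ \cite{Gig}.

In this work we assume only Gromov-Hausdorff convergence and a lower Ricci bound. We show that the part of the limit which the measure misses can be retracted away, and we use this to remove the dimension bound from stability results for tori and other flat manifolds.

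\subsection{Results}

Manifolds are connected. Compact metric measure spaces carry probability measures of full support, and on a closed Riemannian manifold we use the normalized volume. Thus a closed manifold $M$ of any dimension with $\ric_M\ge K$ is an $\RCD(K,\infty)$ space.

\begin{definition}[Soul]\label{def:soul}
Let $(M_i,d_i,\m_i)$ be compact $\RCD(K,\infty)$ spaces such that $(M_i,d_i)$ converges in the Gromov-Hausdorff sense to a compact metric space $(X,d)$. A subsequential weak limit $\m$ of the measures $\m_i$ is called a \emph{limit measure}, and $S=\supp\m$ is called a \emph{soul} of $X$.
\end{definition}

The name refers to the soul of an open manifold of nonnegative sectional curvature \cite{CG72}. Our main result is the counterpart of Sharafutdinov's retraction \cite{Sh}. It makes no regularity assumption on $X$.

\begin{theorem}[Soul theorem]\label{th:soul}
In the setting of Definition \ref{def:soul} there is a continuous map $[0,1]\times X\to X$, $(s,x)\mapsto\rho_s(x)$, with the following properties.
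\begin{enumerate}
\item Each $\rho_s$ is $1$-Lipschitz.
\item We have $\rho_0=\mathrm{id}_X$, $\rho_1(X)=S$, and $\rho_s|_S=\mathrm{id}_S$ for all $s$.
\item If $s\le t\le u$, then $d(\rho_t(x),\rho_u(x))\le d(\rho_s(x),\rho_u(x))$ for all $x\in X$.
\end{enumerate}
In particular, $X$ strongly deformation retracts onto the compact $\RCD(K,\infty)$ space $(S,d,\m)$.
\end{theorem}

Topology can therefore replace the Bishop-Gromov inequality.

\begin{corollary}[Absence of concentration]\label{cor:full}
Let $X$ be a compact metric space whose identity map is not homotopic to a non-surjective map, for instance a closed topological manifold. Let $K\in\R$.
\begin{enumerate}
\item If $X$ is a Gromov-Hausdorff limit of compact $\RCD(K,\infty)$ spaces, then every limit measure $\m$ has full support, and $(X,d,\m)$ is an $\RCD(K,\infty)$ space.
\item For each $r>0$ there are $\delta,c>0$, depending only on $X,K,r$, such that every compact $\RCD(K,\infty)$ space $M$ with $d_{\GH}(M,X)\le\delta$ satisfies $\m_M(B_r(p))\ge c$ for all $p\in M$.
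\end{enumerate}
\end{corollary}

\begin{remark}\label{rem:examples}
Some assumption on $X$ is necessary. In Section \ref{sec:examples} we show that hyperbolic balls, and also a tripod, are limits of closed manifolds with $\ric_{M_i}\ge K_i\to+\infty$. For any such sequence the spectral gap is at least $K_i$, so the soul is a point. Theorem \ref{th:soul} then shows that \emph{every compact limit of manifolds whose Ricci curvature tends to $+\infty$ is contractible}.
\end{remark}

For smooth closed limits we obtain a complete description.

\begin{theorem}[Characterization of smooth limits]\label{th:smooth}
For a closed Riemannian manifold $(X,g)$ and $K\in\R$ the following are equivalent.
\begin{enumerate}
\item $X$ is the Gromov-Hausdorff limit of closed Riemannian manifolds $M_i$, of arbitrary dimensions, with $\ric_{M_i}\ge K-\delta_i$ and $\delta_i\to0$.
\item For every $\epsilon>0$ there is $f\in C^\infty(X)$ with $\ric_X+\nabla^2f\ge(K-\epsilon)g$.
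\end{enumerate}
\end{theorem}

The implication $(2)\Rightarrow(1)$ is Lott's construction \cite{Lott}. The new point is that (1) contains no hypothesis on dimensions or measures.

We next consider almost nonnegative Ricci curvature.

\begin{theorem}[Stability of flat manifolds]\label{th:flat}
Let $M_i$ be closed Riemannian manifolds of arbitrary dimensions with $\ric_{M_i}\ge-\delta_i$, $\delta_i\to0$. Assume that they converge in the Gromov-Hausdorff sense to a compact space $X$, and let $S$ be a soul.
\begin{enumerate}
\item Let $\hat X\to X$ be a connected regular covering with deck group $\Gamma$. Then the preimage of $S$ is isometric to $\R^j\times C$ with $C$ compact, and $\Gamma$ contains $\Z^j$ as a subgroup of finite index.
\item If $X$ is homeomorphic to a closed aspherical manifold, then $X$ is isometric to a flat Riemannian manifold.
\item If $X$ is homeomorphic to a closed $k$-manifold with $b_1(X)\ge k$, then $X$ is isometric to a flat torus.
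\end{enumerate}
\end{theorem}

Thus for every non-flat length metric on a torus there is $\delta>0$ such that no closed manifold with $\ric\ge-\delta$, of any dimension, is $\delta$-close to it. In the flat case, we have a dimension-free and collapsed analogue of \cite[Theorem 1.4(2)]{HKMPR} for almost nonnegative Ricci curvature.

\begin{theorem}[Harmonic maps to flat tori]\label{th:harmonic}
For every flat torus $T$ there are $\delta_0,C>0$, depending only on $T$, such that the following holds. Let $0<\delta\le\delta_0$, and let $M$ be a closed Riemannian manifold of any dimension with $\ric_M\ge-\delta$ and $d_{\GH}(M,T)\le\delta$. Then there is a harmonic map $\Phi:M\to T$ such that:
\begin{enumerate}
\item $\Phi$ is $(1+C\delta)$-Lipschitz and is a $C\sqrt\delta$-Gromov-Hausdorff approximation;
\item $\fint_M\big(|\nabla d\Phi|^2+|d\Phi\,d\Phi^*-\mathrm{Id}|\big)\,d\vol_M\le C\delta$;
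\item $\big|\fint_M\chi\circ\Phi\,d\vol_M\big|\le C\delta$ for every nontrivial character $\chi$ of $T$.
\end{enumerate}
\end{theorem}

\subsection{Strategy of proofs and remarks}

The retraction is obtained from the heat flows of the spaces $M_i$, run for times $t\le\tau_i$, where $\tau_i\to0$ slowly. We use three dimension-free facts about the heat kernel measure issued from a point.
\begin{enumerate}
\item Lipschitz functions have variance $O(t)$. Since $X$ is compact, the heat kernel converges to a Dirac mass. This mass need not sit at the starting point.
\item The entropy is $O(1/t)$. Hence the Dirac mass has reached $S$ at time $\tau_i$.
\item The trajectory is self-contracted in the Wasserstein distance.
\end{enumerate}
The motion may take place on many different time scales. The third fact lets us merge them into a single continuous deformation.

Sturm \cite{St18} used heat flows with a large drift to construct contracting gradient flows of a given semiconvex function. In our situation no such function is given, and $X$ has no curvature bound. Self-contracted curves were introduced in \cite{DLS}.

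For Theorem \ref{th:flat} we prove a splitting theorem for proper $\RCD(0,\infty)$ spaces whose balls have measures bounded below (Theorem \ref{th:split}). It follows the classical outline \cite{CG71,Gig}. The evolution variational inequality replaces Laplacian comparison. Isometries have been obtained from functions with vanishing Hessian in \cite{GKKO,Han18}, see also \cite[Section 4]{HKMPR}; we give a direct argument with heat kernels. Theorem \ref{th:harmonic} is proved separately, by the Bochner technique.

We do not prove a dimension-free version of the scalar curvature theorems of \cite{HKMPR,BX}. We also do not know whether every compact $\RCD(K,\infty)$ space is the soul of a limit of smooth manifolds.

\section{Preliminaries}

\subsection{Heat flow on $\RCD(K,\infty)$ spaces}\label{sec:heat}

Let $(Y,d,\m)$ be a proper $\RCD(K,\infty)$ space with $\supp\m=Y$. It is geodesic. For a Lipschitz function $f$ we write $\Lip f$ for its Lipschitz constant, $\lip f$ for its local slope, and $|\nabla f|\le\lip f$ for its minimal weak upper gradient. Let $P_t$ be the heat semigroup and $h_{t,x}$ the heat kernel measure, so that $P_tf(x)=\int f\,dh_{t,x}$. We write $\Ent$ for the entropy relative to $\m$, and put $I_K(t)=\int_0^te^{Ks}ds$.

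We use the following facts from \cite{AGS14,AGMR,AGS15}. Statements proved there for $L^2$ functions extend to the functions below by truncation.

The curve $t\mapsto h_{t,x}$ is continuous in $(\mathcal P_2(Y),W_2)$ and starts at $\delta_x$. For $t>0$ its entropy is finite and nonincreasing. For $0\le s<t$ and every $\nu\in\mathcal P_2(Y)$ of finite entropy, the evolution variational inequality gives
\begin{equation}\label{evi}
e^{K(t-s)}W_2^2(h_{t,x},\nu)-W_2^2(h_{s,x},\nu)\le2I_K(t-s)\big(\Ent\nu-\Ent h_{t,x}\big).
\end{equation}
Moreover,
\begin{equation}\label{contr}
W_2(h_{t,x},h_{t,y})\le e^{-Kt}d(x,y).
\end{equation}
For Lipschitz $f$ and $t>0$ we have, at every point,
\begin{align}
(\lip P_tf)^2&\le e^{-2Kt}P_t|\nabla f|^2,\label{be}\\
P_tf^2-(P_tf)^2&\le2I_{-2K}(t)(\Lip f)^2.\label{poinc}
\end{align}
Letting $t\to0$ in \eqref{be} gives the local Sobolev-to-Lipschitz property: if $|\nabla f|\le L$ a.e.\ on an open set, then $\lip f\le L$ there. For bounded Borel $f$, the function $P_tf$ is Lipschitz and
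\begin{equation}\label{revpoinc}
2I_{2K}(t)|\nabla P_tf|^2\le P_tf^2-(P_tf)^2\qquad\m\text{-a.e.}
\end{equation}
If in addition $\inf f>0$, the logarithmic Harnack inequality holds:
\begin{equation}\label{harnack}
P_t(\log f)(y)\le\log P_tf(x)+\frac{d(x,y)^2}{4I_{2K}(t)}.
\end{equation}
Taking $f=\epsilon+1_A$ and letting $\epsilon\to0$ shows that the measures $h_{t,x}$, $x\in Y$, have the same null sets. Hence each is equivalent to $\m$.

We need two more results. By Rajala and Sturm \cite{RS}, the optimal coupling between two absolutely continuous measures in $\mathcal P_2(Y)$ is unique and is induced by a map. By \cite{AGS14,GMS}, if $\RCD(K,\infty)$ spaces converge in the measured Gromov-Hausdorff sense, or in its pointed version with limit base point in the support, then the support of the limit measure is an $\RCD(K,\infty)$ space.

\subsection{Self-contracted curves}

\begin{lemma}\label{lem:param}
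For every function $N:(0,\infty)\to\mathbb N$ there is a modulus of continuity $\omega$ with the following property. Let $c:[0,\tau]\to(E,d)$ be a continuous curve in a metric space such that
\begin{equation}\label{sc}
d(c(t),c(u))\le2\,d(c(s),c(u))\qquad\text{for }s\le t\le u.
\end{equation}
Assume that, for every $\epsilon>0$, each $\epsilon$-separated subset of its image has at most $N(\epsilon)$ points. Then there is an increasing homeomorphism $\theta:[0,\tau]\to[0,1]$ such that $c\circ\theta^{-1}$ has modulus of continuity $\omega$.
\end{lemma}

\begin{proof}
Fix $j\ge1$ and put $\epsilon=2^{-j}$. Set $t_0=0$, and let $t_{l+1}$ be the first time after $t_l$ at which the distance from $c(t_l)$ equals $\epsilon$, as long as such a time exists. For $a<b$, \eqref{sc} gives
\[
d(c(t_a),c(t_b))\ge\tfrac12d(c(t_{b-1}),c(t_b))=\epsilon/2.
\]
Thus these times divide $[0,\tau]$ into at most $N_j=N(2^{-j-1})$ intervals, and the image of each interval has diameter at most $2\epsilon$.

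Let $\theta_j:[0,\tau]\to[0,1]$ be the increasing piecewise linear homeomorphism mapping these intervals to intervals of equal length. Put $\theta=\sum_{j\ge1}2^{-j}\theta_j$. If $|\theta(t)-\theta(u)|<2^{-j}/N_j$, then $|\theta_j(t)-\theta_j(u)|<1/N_j$. So $t$ and $u$ lie in the same or adjacent intervals, and $d(c(t),c(u))\le4\cdot2^{-j}$.
\end{proof}

\subsection{Coverings}

An $\eta$-approximation is a Borel map which changes distances by at most $\eta$ and has $\eta$-dense image. The following lemma is standard, compare \cite{SW}. We include the proof to show that its constants do not involve the dimension.

\begin{lemma}\label{lem:cover}
Let $X$ be a compact geodesic space, and let $\hat X\to X$ be a connected regular covering with deck group $\Gamma$ and the lifted length metric. There are $\eta_0,C>0$ such that the following holds. If $M$ is a closed Riemannian manifold and $\phi:M\to X$ is an $\eta$-approximation with $\eta\le\eta_0$, then there are a connected $\Gamma$-covering $\hat M\to M$ and an equivariant lift $\hat\phi:\hat M\to\hat X$ with $\eta$-dense image such that
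\begin{equation}\label{distortion}
|d(\hat\phi(p),\hat\phi(q))-d(p,q)|\le C\eta\,(1+d(p,q))\qquad\text{for all }p,q\in\hat M.
\end{equation}
\end{lemma}

\begin{proof}
Choose $r>0$ such that nontrivial elements of $\Gamma$ move every point by at least $100r$, and let $\eta\le r/10$. Let $\hat M$ be the set of pairs $(p,\hat x)$ with $\hat x$ over $\phi(p)$, and put $\hat\phi(p,\hat x)=\hat x$. Given such a pair and $q\in B_{5r}(p)$, exactly one lift of $\phi(q)$ lies within distance $6r$ of $\hat x$. This defines a section over $B_{5r}(p)$. Two such sections which agree at one point agree on their common domain, so they define a $\Gamma$-covering.

If either $d(p,q)$ or $d(\hat\phi(p),\hat\phi(q))$ is at most $4r$, then $q\in\hat M$ lies on the section centered at $p\in\hat M$, and the two distances differ by at most $\eta$. Subdividing geodesics of $\hat M$ and of $\hat X$ into pieces of length at most $r$ proves connectedness and \eqref{distortion}.
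\end{proof}

\section{Retraction onto the soul}

\begin{proof}[Proof of Theorem \ref{th:soul}]
Realize the convergence in a compact metric space $Z$ containing $X$ and all the $M_i$, so that $M_i\to X$ in the Hausdorff distance and $\m_i\to\m$ weakly. Put $D=\diam Z$. The space $(\mathcal P(Z),W_2)$ is compact. Denote the heat semigroup and heat kernel of $M_i$ by $P^i_t$ and $h^i_{t,p}$. That $(S,d,\m)$ is an $\RCD(K,\infty)$ space follows from the stability theorem recalled in Section \ref{sec:heat}. We construct $\rho$ in four steps.

\smallskip
\textbf{Step 1: Choice of the final time.} Apply \eqref{evi} with $s=0$ and $\nu=\m_i$, which has entropy zero. This gives
\[
\Ent h^i_{t,p}\le\frac{D^2}{2I_K(t)}\qquad\text{for all }p\in M_i.
\]
For a probability measure $\mu$ and a Borel set $A$, Jensen's inequality on $A$ and on its complement gives
\[
\mu(A)\log\frac1{\m_i(A)}\le\Ent\mu+\log2.
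\]
For $j\in\mathbb N$, the set $A_j=\{z\in Z:d(z,S)\ge1/j\}$ is closed and $\m$-null, so $\m_i(A_j)\to0$. Consequently, for each fixed $j$,
\[
\sup_{p\in M_i}h^i_{1/j,p}(A_j)\to0\qquad\text{as }i\to\infty.
\]
A diagonal choice gives $\tau_i>0$ with $\tau_i\to0$ and
\begin{equation}\label{arrival}
\sup_{p\in M_i}\int d(z,S)\,dh^i_{\tau_i,p}(z)\to0.
\end{equation}
We may assume that $e^{|K|\tau_i}\le2$.

\smallskip
\textbf{Step 2: Reparametrization.} For $0\le s<t\le u\le\tau_i$, apply \eqref{evi} with $\nu=h^i_{u,p}$. The right-hand side is nonpositive because entropy decreases along the flow. Thus
\begin{equation}\label{selfcontr}
W_2(h^i_{t,p},h^i_{u,p})\le e^{|K|\tau_i/2}\,W_2(h^i_{s,p},h^i_{u,p}).
\end{equation}
Let $E_i$ be the space of $2$-Lipschitz maps $M_i\to(\mathcal P(Z),W_2)$, with the supremum distance. By \eqref{contr}, the formula $c_i(t)(p)=h^i_{t,p}$ defines a curve $c_i:[0,\tau_i]\to E_i$. It is continuous, since $M_i$ is compact and $c_i(t)(p)$ is continuous in $t$ and uniformly Lipschitz in $p$. By \eqref{selfcontr} it satisfies \eqref{sc}.

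Each $M_i\subset Z$ has an $\epsilon$-net whose cardinality is bounded independently of $i$, and $\mathcal P(Z)$ has a finite $\epsilon$-net. An element of $E_i$ is determined up to $O(\epsilon)$ by its approximate values on the first net. Hence the cardinality of an $\epsilon$-separated subset of $E_i$ is bounded independently of $i$.

Lemma \ref{lem:param} now gives increasing homeomorphisms $t_i:[0,1]\to[0,\tau_i]$ for which the maps
\[
G_i:[0,1]\times M_i\to\mathcal P(Z),\qquad G_i(s,p)=h^i_{t_i(s),p},
\]
are uniformly equicontinuous. By the Arzel\`a-Ascoli theorem, after passing to a subsequence there is a continuous map $G:[0,1]\times X\to\mathcal P(X)$ such that
\begin{equation}\label{Gconv}
G_i(s,p_i)\to G(s,x)\qquad\text{whenever }M_i\ni p_i\to x.
\end{equation}

\smallskip
\textbf{Step 3: The limit measures are Dirac masses.} Let $f$ be a Lipschitz function on $Z$. By \eqref{poinc}, its variance with respect to $G_i(s,p_i)$ is at most $2I_{-2K}(\tau_i)(\Lip f)^2$, which tends to zero. So every Lipschitz function has variance zero with respect to $G(s,x)$. It follows that
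\[
G(s,x)=\delta_{\rho_s(x)}
\]
for a continuous map $(s,x)\mapsto\rho_s(x)\in X$. Clearly $\rho_0=\mathrm{id}_X$. Since $\tau_i\to0$, passing to the limit in \eqref{contr} and \eqref{selfcontr} gives (1) and (3). Passing to the limit in \eqref{arrival} gives $\rho_1(X)\subset S$.

\smallskip
\textbf{Step 4: The soul is fixed.} Let $f$ again be Lipschitz on $Z$. The spectral theorem and the inequality $(1-e^{-t\lambda})^2\le t\lambda$ give
\[
\int|P^i_{t_i(s)}f-f|^2\,d\m_i\le\tau_i\int|\nabla f|^2\,d\m_i\le\tau_i(\Lip f)^2.
\]
By \eqref{Gconv}, the integrands on the left converge uniformly, with respect to the convergence $M_i\to X$, to the continuous function $|f\circ\rho_s-f|^2$. This function therefore has $\m$-integral zero, and so it vanishes on $S$. As $f$ is arbitrary, $\rho_s|_S=\mathrm{id}_S$. This proves (2).
\end{proof}

\section{Splitting in infinite dimension}

\begin{theorem}\label{th:split}
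Let $(Y,d,\m)$ be a proper $\RCD(0,\infty)$ space such that
\[
\inf_{y\in Y}\m(B_r(y))>0\qquad\text{for every }r>0.
\]
If $\gamma$ is a line in $Y$, then $Y$ is isometric to a product $\R\times Y'$, in which the first coordinate is a Busemann function of $\gamma$.
\end{theorem}

\begin{proof}
Put $b^\pm(x)=\lim_{L\to\infty}\big(d(x,\gamma(\pm L))-L\big)$.

\smallskip
\textbf{Step 1: The Busemann functions are harmonic.} For $\mu\in\mathcal P_2(Y)$, expanding the square and using dominated convergence gives
\begin{equation}\label{Wbus}
W_2(\mu,\delta_{\gamma(L)})-L\to\int b^+d\mu\qquad\text{as }L\to\infty.
\end{equation}
Fix $x\in Y$ and $t,r>0$. Let $\nu_L$ be the normalized restriction of $\m$ to $B_r(\gamma(L))$. By hypothesis, $\Ent\nu_L$ is bounded above independently of $L$. Hence \eqref{evi} gives
\[
W_2^2(h_{t,x},\nu_L)-W_2^2(\delta_x,\nu_L)\le C,
\]
with $C$ independent of $L$. Divide by the sum of the two distances, which tends to infinity. Since $W_2(\nu_L,\delta_{\gamma(L)})\le r$, \eqref{Wbus} yields $P_tb^+(x)\le b^+(x)+2r$. Letting $r\to0$, we get $P_tb^+\le b^+$. Likewise $P_tb^-\le b^-$.

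The function $b^++b^-$ is nonnegative and vanishes at $\gamma(0)$. Its integral against $h_{t,\gamma(0)}$ is therefore zero. This measure has full support, so $b^++b^-\equiv0$. Thus $b:=b^-=-b^+$ is $1$-Lipschitz and satisfies $P_tb=b$.

For $s\in\R$, call $(x,x')$ an \emph{$s$-pair} if $d(x,x')=|s|$ and $b(x')=b(x)+s$. Taking limits of geodesics from $x$ to $\gamma(\pm L)$, we see that for all $x$ and $s$ there is an $s$-pair $(x,x')$.

\smallskip
\textbf{Step 2: A flow of isometries.} Fix $s\in\R$ and $t>0$. For an $s$-pair $(x,x')$, let $\pi$ be the optimal coupling of $h_{t,x}$ and $h_{t,x'}$. By Step 1 and \eqref{contr},
\[
\int\big(b(y')-b(y)\big)\,d\pi(y,y')=s,\qquad\int d(y,y')^2\,d\pi(y,y')\le s^2.
\]
Since $b$ is $1$-Lipschitz, $\pi$ is concentrated on $s$-pairs. Conversely, the same Lipschitz bound shows that every coupling concentrated on $s$-pairs is optimal.

It follows that the average of the couplings associated with two $s$-pairs is optimal. Its marginals are absolutely continuous, so by \cite{RS} it is induced by a map. The two couplings are thus induced by the same map. All heat kernel measures are equivalent to $\m$, so there is a single Borel map $F:Y\to Y$ with
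\begin{equation}\label{push}
F_\#h_{t,x}=h_{t,x'}\qquad\text{for every $s$-pair }(x,x').
\end{equation}

Let $f$ be bounded and $1$-Lipschitz, and put $g=f\circ F$. By \eqref{push} and \eqref{poinc}, for every $s$-pair $(x,x')$ we have $P_tg(x)=P_tf(x')$ and
\[
P_tg^2(x)-(P_tg(x))^2=P_tf^2(x')-(P_tf(x'))^2\le2t.
\]
By \eqref{revpoinc} and the Sobolev-to-Lipschitz property, $P_tg$ is $1$-Lipschitz. Hence any two $s$-pairs $(x,x')$, $(y,y')$ satisfy $|P_tf(x')-P_tf(y')|\le d(x,y)$. Letting $t\to0$ and varying $f$, we conclude that
\[
d(x',y')\le d(x,y).
\]

In particular $x'$ is determined by $x$; write $x'=F_s(x)$. The map $F_s$ is $1$-Lipschitz with inverse $F_{-s}$, so it is an isometry. Uniqueness gives $F_{s+s'}=F_sF_{s'}$ when $s,s'$ have the same sign, and hence for all $s,s'$. The couplings above are concentrated on the graph of $F_s$, so
\begin{equation}\label{commute}
(F_s)_\#h_{t,x}=h_{t,F_s(x)}.
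\end{equation}

\smallskip
\textbf{Step 3: Orthogonality.} Let $g$ be Lipschitz and invariant under the flow. By \eqref{commute}, $P_tg$ is also invariant. Thus $P_t(b+\epsilon g)=b+\epsilon P_tg$ increases at unit speed along flow lines, and \eqref{be} gives
\[
1\le P_t|\nabla(b+\epsilon g)|^2\qquad\text{for all }\epsilon\in\R.
\]
For $\epsilon=0$, together with $|\nabla b|\le1$, this shows that $|\nabla b|=1$ a.e. The term linear in $\epsilon$ then gives $P_t\langle\nabla b,\nabla g\rangle=0$ for every $t>0$. Therefore $\langle\nabla b,\nabla g\rangle=0$, and
\begin{equation}\label{orth}
|\nabla(\alpha g+\beta b)|^2=\alpha^2|\nabla g|^2+\beta^2\qquad\m\text{-a.e., for all }\alpha,\beta\in\R.
\end{equation}

Put $Y'=\{b=0\}$ and $\Pi(x)=F_{-b(x)}(x)\in Y'$. For fixed $y$, the function $g(x)=\min_sd(x,F_s(y))$ is invariant and $1$-Lipschitz. By \eqref{orth}, $\alpha g+\beta b$ is $1$-Lipschitz whenever $\alpha^2+\beta^2=1$. Hence, for every $s$,
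\[
d(x,F_s(y))^2\ge g(x)^2+\big(b(x)-b(y)-s\big)^2.
\]
The minimum defining $g(x)$ is therefore attained at $s=b(x)-b(y)$, so $g(x)=d(\Pi(x),\Pi(y))$. We obtain
\begin{equation}\label{lower}
d(x,y)^2\ge d(\Pi(x),\Pi(y))^2+(b(x)-b(y))^2.
\end{equation}
In particular $\Pi$ is a $1$-Lipschitz retraction, and $(Y',d)$ is geodesic.

\smallskip
\textbf{Step 4: The reverse inequality.} Let $f_0$ be $1$-Lipschitz, let $\kappa$ be a smooth compactly supported probability density on $\R$, and put $f=\int f_0\circ F_s\,\kappa(s)\,ds$. Then $f$ is $1$-Lipschitz. Its derivative $\partial f$ along the flow is $\Lambda$-Lipschitz, where $\Lambda=\|\kappa'\|_{L^1}$.

Fix $y\in Y$, and put $a=\partial f(y)$, $\Pi_y=F_{b(y)}\circ\Pi$ and $g=f\circ\Pi_y$. Then
\begin{equation}\label{taylor}
f(x)-g(x)-a\big(b(x)-b(y)\big)=\int_0^{b(x)-b(y)}\big(\partial f(F_s\Pi_y(x))-a\big)\,ds.
\end{equation}
The right-hand side is $3\Lambda r$-Lipschitz on $B_r(y)$. As $g$ is invariant, \eqref{orth} gives $|\nabla g|^2+a^2\le(1+3\Lambda r)^2$ a.e.\ on $B_r(y)$. By the local Sobolev-to-Lipschitz property, letting $r\to0$,
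\begin{equation}\label{slope}
\lip g(y)\le\sqrt{1-a^2}.
\end{equation}

Now let $\zeta:[0,1]\to Y'$ be a geodesic of constant speed $\ell$, and put $\sigma(t)=F_{s_0+vt}(\zeta(t))$, where $s_0,v\in\R$. Apply \eqref{taylor} and \eqref{slope} at $y=\sigma(t)$. Since $d(\Pi_y\sigma(t'),y)=\ell|t'-t|$, the slope of $f\circ\sigma$ at $t$ is at most
\[
\sqrt{1-a^2}\,\ell+|a||v|\le\sqrt{\ell^2+v^2}.
\]
Integrate in $t$, choose $f_0=d(\sigma(0),\cdot)$, and let $\kappa$ converge to $\delta_0$. This gives $d(\sigma(0),\sigma(1))\le\sqrt{\ell^2+v^2}$. Thus equality holds in \eqref{lower}, and $(b,\Pi):Y\to\R\times Y'$ is an isometry.
\end{proof}

\begin{corollary}\label{cor:cocompact}
Let $Y$ be a proper $\RCD(0,\infty)$ space, and let $\Gamma$ be a discrete cocompact group of measure preserving isometries. Then $Y$ is isometric to $\R^j\times C$ with $C$ compact, and $\Gamma$ contains $\Z^j$ as a subgroup of finite index.
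\end{corollary}

\begin{proof}
Cocompactness and full support give the hypothesis of Theorem \ref{th:split}. The rest is the argument of \cite{CG71}. Write $Y=\R^j\times C$ with $j$ maximal, which is possible because closed balls are compact. If $C$ contained a line, its Busemann function in $Y$ would depend only on the $C$-coordinate, and the associated flow would preserve the $\R^j$-coordinate. Theorem \ref{th:split} would then split a further line from $C$. Hence $C$ contains no line.

Every line of $Y$ is therefore parallel to $\R^j$, and isometries of $Y$ are products of isometries of the factors. The induced action on $C$ is cocompact. A noncompact proper geodesic space with a cocompact isometry group contains a line, so $C$ is compact. Consequently $\Gamma$ acts on $\R^j$ with finite kernel and discrete cocompact image. By Bieberbach's theorem, a subgroup of finite index is an extension of $\Z^j$ by a finite group, and such an extension contains $\Z^j$ with finite index.
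\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Corollary \ref{cor:full} and Theorem \ref{th:smooth}}

\begin{proof}[Proof of Corollary \ref{cor:full}]
A closed $k$-manifold $X$ satisfies the hypothesis, because $H_k(X;\Z_2)\ne0$ whereas $H_k(X\setminus\{x\};\Z_2)=0$ for every $x$.

The map $\rho_1$ in Theorem \ref{th:soul} is homotopic to the identity and has image $S$. So $S=X$, which proves (1).

If (2) failed, there would be $\RCD(K,\infty)$ spaces $M_i\to X$ and points $p_i\in M_i$ with $\m_i(B_r(p_i))\to0$. Pass to a subsequence with $p_i\to x$ and $\m_i\to\m$. Then $\m(B_{r/2}(x))=0$, contradicting (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:smooth}]
Assume (1) and fix $\epsilon>0$. By Corollary \ref{cor:full}, $X$ carries a measure $\m$ of full support for which it is a $\CD(K-\epsilon/2,\infty)$ space. Han's measure rigidity theorem \cite{Han20} states that such a measure on a closed Riemannian manifold has the form $e^{-f_0}\vol_X$, where $f_0$ is semiconvex and
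\[
\ric_X+\nabla^2f_0\ge(K-\epsilon/2)g\qquad\text{almost everywhere.}
\]
By semiconvexity, this inequality also holds in the sense of distributions. The Riemannian convolution of Greene and Wu \cite{GW} preserves a continuous lower bound for the Hessian up to an arbitrarily small error. It yields a smooth $f$ as in (2).

Conversely, given $f$ as in (2), consider as in \cite{Lott} the warped product
\[
\big(X\times\mathbb S^q,\;g+\eta^2e^{-2f/q}g_{\mathbb S^q}\big),\qquad q\ge2.
\]
Its horizontal Ricci tensor is $\ric_X+\nabla^2f-q^{-1}df\otimes df$, and its mixed Ricci tensor vanishes. For fixed $q$, its vertical Ricci curvature tends to $+\infty$ as $\eta\to0$. Choosing first $q$ large and then $\eta$ small, we get a manifold with $\ric\ge K-2\epsilon$ which is $\epsilon$-close to $X$.
\end{proof}

\subsection{Proof of Theorem \ref{th:flat}}

Pass to the subsequence defining $S=\supp\m$. Let $\phi_i:M_i\to X$ be $\eta_i$-approximations, with $\eta_i\to0$ and $(\phi_i)_\#\m_i\to\m$.

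We first prove (1). Let $\hat\phi_i:\hat M_i\to\hat X$ be given by Lemma \ref{lem:cover}, and let $\hat\m_i$ be the lift of $\m_i$. The measure $(\hat\phi_i)_\#\hat\m_i$ is the lift of $(\phi_i)_\#\m_i$. It therefore converges, against compactly supported continuous functions, to the lift $\hat\m$ of $\m$. The support of $\hat\m$ is the preimage $\hat S$ of $S$.

Choose base points converging to a point of $\hat S$. By \eqref{distortion}, the spaces $(\hat M_i,\hat\m_i)$ converge to $(\hat X,\hat\m)$ in the pointed measured Gromov-Hausdorff sense. Since $\ric_{\hat M_i}\ge-\delta_i$, the space $(\hat S,d,\hat\m)$ is $\RCD(-\epsilon,\infty)$ for every $\epsilon>0$, and hence $\RCD(0,\infty)$. It is proper, and $\Gamma$ acts on it freely, discretely and cocompactly by measure preserving isometries. Corollary \ref{cor:cocompact} gives (1).

Now suppose that $X$ is a closed topological $k$-manifold. By Corollary \ref{cor:full} we have $S=X$. Applying (1) to the universal covering gives
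\[
\tilde X=\R^j\times C,
\]
and $\pi_1(X)$ contains $\Z^j$ with finite index. By invariance of domain, $j\le k$. If $j=k$, then each slice $\R^k\times\{c\}$ is open and closed, so $\tilde X=\R^k$ and $X$ is flat.

If $X$ is aspherical, a finite cover of it is a closed $k$-manifold homotopy equivalent to a $j$-torus. So $j=k$, which proves (2). If $b_1(X)\ge k$, then $j\ge b_1(X)\ge k$, and $X$ is again flat. A closed flat $k$-manifold with $b_1=k$ has trivial holonomy and is a torus. This proves (3). \qed

\subsection{Proof of Theorem \ref{th:harmonic}}

Write $T=\R^k/\Lambda$. The constants $c,C>0$ depend only on $T$. Apply Lemma \ref{lem:cover} to a $C\delta$-approximation $M\to T$ to obtain $\hat\phi:\hat M\to\R^k$. By Hodge theory there is a $\Lambda$-equivariant harmonic map $\hat\Phi:\hat M\to\R^k$. Let $\Phi:M\to T$ be the induced map. The difference $\hat\Phi-\hat\phi$ descends to a bounded map on $M$. Fix a unit vector $\xi\in\R^k$, and put
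\[
u=\xi\cdot\hat\Phi,\qquad w=|\nabla u|^2.
\]
Then $w$ is a smooth function on $M$.

\smallskip
\textbf{Step 1: Bounds from the periods.} By \eqref{distortion}, the function
\[
f(p)=\inf_{q\in\hat M}\big\{\xi\cdot\hat\phi(q)+(1+C\delta)d(p,q)\big\}
\]
is finite and $(1+C\delta)$-Lipschitz, and it has the same periods as $u$. Harmonic forms minimize the $L^2$ norm in their class, so $\fint w\le1+C\delta$.

Next fix $p$, and choose $q$ with $\hat\phi(q)-\hat\phi(p)=L\xi+O(1)$, where $L\to\infty$. Then $u(q)-u(p)=L+O(1)$, while $d(p,q)\le(1+C\delta)L+O(1)$. Hence $\sup w\ge1-C\delta$.

\smallskip
\textbf{Step 2: Comparison of supremum and mean.} Let $p_t(x,y)$ be the heat kernel of $M$ relative to the normalized volume. Apply \eqref{harnack} with $t=1$ to $p_1(y,\cdot)$. Its left-hand side is an entropy relative to a probability measure, hence is nonnegative. Since $\diam M\le C$, we get
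\[
p_2(x,y)\ge c\qquad\text{for all }x,y\in M,
\]
where we may take $c<1$. If a function $g$ has mean zero and $g\le a$, it follows that
\[
P_2g(x)=\fint(p_2(x,y)-c)g(y)\,d\vol_M(y)\le(1-c)a.
\]
By iteration, $P_tg\le(1-c)^{\lfloor t/2\rfloor}a$. Bochner's formula gives
\begin{equation}\label{bochner}
\Delta w\ge2|\nabla^2u|^2-2\delta w.
\end{equation}
Taking $g=-\Delta w$ and $a=2\delta\sup w$, we obtain
\[
w-\fint w=\int_0^\infty P_t(-\Delta w)\,dt\le\frac{4\delta}{c}\sup w.
\]
Together with Step 1, for small $\delta$ this yields $w\le1+C\delta$ and $\fint w\ge1-C\delta$. Thus
\begin{equation}\label{gram}
\fint|w-1|\le C\delta.
\end{equation}
Since $\xi$ is arbitrary, $\Phi$ is $(1+C\delta)$-Lipschitz. Integrating \eqref{bochner} and polarizing \eqref{gram} gives (2).

A nontrivial character satisfies $\chi\circ\Phi=e^{i\lambda u}$ for some unit vector $\xi$ and some $\lambda>0$. Integrating $\Delta e^{i\lambda u}=-\lambda^2we^{i\lambda u}$ gives $\fint we^{i\lambda u}=0$. So (3) follows from \eqref{gram}.

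\smallskip
\textbf{Step 3: Approximation.} Put $e=\hat\Phi-\hat\phi$ and $L=\delta^{-1/2}$. Given $p,q\in\hat M$ and a unit vector $\xi$, replace $q$ by a $\Lambda$-translate so that $v=\hat\phi(q)-\hat\phi(p)$ satisfies $|v-L\xi|\le\diam T$. This does not change $e(q)$. For small $\delta$ we have $|v|-\xi\cdot v\le C/L$. By the Lipschitz bound and \eqref{distortion},
\[
\xi\cdot(e(q)-e(p))\le(1+C\delta)d(p,q)-\xi\cdot v\le C\delta L+C/L\le C\sqrt\delta.
\]
Hence $\Phi$ is within $C\sqrt\delta$ of a translate of the original approximation. This completes the proof of (1). \qed

\subsection{Limits with a proper soul}\label{sec:examples}

We conclude with the examples announced in Remark \ref{rem:examples}.

\begin{proposition}\label{prop:examples}
Let $u$ be a smooth function on a Riemannian manifold $(N,g)$, positive somewhere. Assume that $\Omega=\{u\ge0\}$ is compact and connected, and that $\nabla^2u\le-cg$ on $\Omega$ for some $c>0$. Then $\Omega$, with its length metric, is a Gromov-Hausdorff limit of closed manifolds with $\ric_{M_i}\ge K_i\to+\infty$.
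\end{proposition}

\begin{proof}
Strict concavity and connectedness imply that $du\ne0$ on $\partial\Omega$, and that $\partial\Omega$ is strictly convex. For $q\ge2$ and small $\eta>0$, let $M$ be the closed hypersurface
\[
\{G=0\}\subset N\times\R^{q+1},\qquad G(x,z)=\eta^{-2}|z|^2-u(x).
\]
On $M$ we have $|\nabla G|\le A/\eta$, where $A^2=\max_\Omega(|\nabla u|^2+4u)$. The Hessian of $G$ is at least $c$ in all directions, and equals $2\eta^{-2}$ in the directions of $\R^{q+1}$. Thus all principal curvatures $\kappa_a$ are at least $c\eta/A$, and at least $q$ of them are at least $2/(\eta A)$. By the Gauss equation,
\[
\ric_M\ge\min_a\Big(\kappa_a\sum_{b\ne a}\kappa_b\Big)-C\ge\frac{2c(q-1)}{A^2}-C,
\]
where $C$ depends only on $N$ and $\Omega$.

The projection $M\to\Omega$ is onto and $1$-Lipschitz, and its fibers have diameter at most $\pi\eta\sqrt{\max u}$. A geodesic $\sigma$ in $\Omega$ lifts to the curve $(\sigma,\eta\sqrt{u\circ\sigma}\,e_1)$. Since $u\circ\sigma$ is concave, this increases length by at most $2\eta\sqrt{\max u}$. Letting $q\to\infty$ and $\eta\to0$ finishes the proof.
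\end{proof}

The proposition applies to balls in hyperbolic space. More generally, let $Q$ be a compact convex subset of a Hadamard manifold and let $o\in Q$. Smoothing the strictly convex function $d(\cdot,Q)+\eta\,d(\cdot,o)^2$ as in \cite{GW} gives domains $\Omega$ as above which converge to $Q$. Filled equilateral triangles of fixed side length, in hyperbolic planes whose curvature tends to $-\infty$, converge to a tripod. By a diagonal argument, the tripod is a limit of closed manifolds whose Ricci curvature tends to $+\infty$. So the retraction in Theorem \ref{th:soul} can be nontrivial, and geodesics of $X$ can branch.

\end{document}
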